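\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf Type constants and symmetric bases\\[2pt]
of subspaces of matrix algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study how large $k$ must be for a given normed space to embed into
the $k\times k$ matrices with the operator norm. We prove that the
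type $2$ constant of an arbitrary space of such matrices is attained,
up to a power of $\log\log k$, on about $\log k$ vectors. For every
space with a symmetric basis, we give a formula for the least
distortion of an embedding, up to a logarithmic factor in the
distortion and in $\log k$.
\end{abstract}

\section{Introduction}

Every real normed space $X$ of dimension $n$ embeds with distortion
$2$ into $\ell_{\infty}^{k}$ with $k=5^{n}$. A theorem of Maurey (see
\cite{p1}) says that exponential size cannot be avoided when the dual
of $X$ has nontrivial type (see \cite{st} for related results). The
situation changes when diagonal matrices are replaced by the algebra
$M_{k}$ of all complex $k\times k$ matrices with the operator norm,
since $\ell_{2}^{k}$ is isometric to a space of rows. One would like
to know which spaces embed into $M_{k}$, and what takes the place of
Maurey's theorem. This is the case $p=\infty$ of the tight embedding
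problem that Schechtman \cite{sc} raised for the Schatten classes
$S_{p}$ with $p<\infty$. Its operator space version was studied by
Pisier \cite{p2}.

The standard obstruction comes from type. Let $g_{1},g_{2},\dots$ be
independent standard Gaussian variables. The {\em type $2$ constant of
$X$ on $n$ vectors} is the least number $T_{n}(X)$ such that
$$\E\Big\|\sum_{j=1}^{n}g_{j}x_{j}\Big\|^{2}\le
T_{n}(X)^{2}\sum_{j=1}^{n}\|x_{j}\|^{2}\ \ \ \mbox{ for
}x_{1},\dots,x_{n}\in X,$$
and the {\em type $2$ constant} is $T(X)=\sup_{n}T_{n}(X)$. Two
theorems of Tomczak-Jaegermann apply to a subspace $X$ of $M_{k}$. By
\cite{tj1}, $T(X)$ is at most a constant times $\sqrt{\log 2k}$. By
\cite{tj2}, $T(X)$ is attained up to a constant on $\dim X$ vectors.
The first takes no account of the geometry of $X$, and in the second
the number of vectors may be of order $k^{2}$.

More is known about subspaces with a symmetric basis. Johnson, Maurey,
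Schechtman and Tzafriri \cite{jmst} proved that the norm of such a
subspace of $L_{p}$, $2<p<\infty$, is equivalent to a combination of
the $\ell_{p}$ and $\ell_{2}$ norms. Junge and Xu \cite{jx} extended
this to noncommutative $L_{p}$ (see also \cite{ns}). The constants in
these theorems grow like a power of $p$. To reach the operator norm
one takes $p$ of order $\log k$, so that a power of $\log k$ is lost.

Our first main result concerns arbitrary subspaces. Let $m\ge 2$ be an
integer with $m\ge\log 2k$. We prove that every subspace $X$ of
$M_{k}$ satisfies
\begin{equation}\label{eintro1}
T(X)\le c\,(\log m)^{7/2}\,T_{m}(X),
\end{equation}
where $c$ is an absolute constant. Thus about $\log k$ vectors
suffice, whatever the dimension of $X$, and in general this many are
needed. If $X$ has type $p$, it follows that the bound $\sqrt{\log k}$
improves to $(\log k)^{1/p-1/2}$, up to a power of $\log\log k$. If
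$X$ also has cotype $2$, the same bound holds for its distance to
Euclidean space. For such spaces this is a substitute for Maurey's
theorem: $\log k$ controls the distance to Euclidean space, although
it does not control the dimension.

Our second main result concerns a norm $\|\cdot\|_{X}$ on $\R^{n}$,
$n\ge m$, which is invariant under permutations and changes of sign.
Let $x^{*}$ be the decreasing rearrangement of $(|x_{i}|)$. Let $x'$
consist of the first $m$ entries of $x^{*}$, and let $\bar{x}$ be
$x^{*}$ with those entries lowered to $x^{*}_{m}$. Consider
\begin{equation}\label{eintro2}
\|x'\|_{X}+\omega_{m}\Big(\sum_{i=1}^{n}\bar{x}_{i}^{2}\Big)^{1/2},
\end{equation}
where $\omega_{m}$ is the largest number for which the second term
never exceeds $\|x\|_{X}$. Let $\kappa_{m}(X)$ be the supremum of the
ratio of $\|x\|_{X}$ to (\ref{eintro2}). We prove that every embedding
of $X$ into $M_{k}$ has distortion at least
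$\kappa_{m}(X)/(32\log(en/m))$. We also construct an embedding with
distortion $12\kappa_{m}(X)$ into matrices of size at most
$(6en/m)^{m}$. Roughly speaking, a symmetric norm can be realized in
$M_{k}$ exactly when it is Euclidean apart from the $\log k$ largest
coordinates.

Both proofs use Stahl's theorem \cite{stahl}, by which the trace
exponential is a Laplace transform along every line. Tropp (\cite{tr1},
\cite{tr2}) used this theorem to compare expected trace exponentials
of random matrices, and a comparison of that kind is enough for
symmetric norms. It is not enough for (\ref{eintro1}), because the
exponential moments of a short random sum can be dominated by rare
samples. We therefore work with the expected {\em logarithm} of the
trace exponential, and interpolate between a sum of about $m$ vectors
and a Gaussian vector. The error comes from the places where the
gradient of this function changes abruptly. We estimate it by
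projecting the gradient onto a convex set whose Gaussian width is
controlled by $T_{m}(X)$.

We do not know whether the logarithmic factors in either result can be
removed, and we prove no counterpart of (\ref{eintro1}) for cotype.

There are three further sections. Section 2 contains the inequalities
for trace exponentials. Section 3 is devoted to (\ref{eintro1}) and
its consequences, and Section 4 to spaces with a symmetric basis.

\section{Some inequalities for general trace exponentials}

Here we fix the notation, state Stahl's theorem, and derive from it
one inequality for the trace exponential and one for its logarithm.

All normed spaces, including $M_{k}$, are regarded as real. The letter
$c$ denotes a positive absolute constant, whose value may change from
line to line. Throughout the paper $m$ is an integer such that
\begin{equation}\label{em}
m\ge 2\ \ \mbox{ and }\ \ 2k\le e^{m}.
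\end{equation}
On $\R^{n}$ we write $|\cdot|$ for the Euclidean norm, $B_{2}$ and
$B_{1}$ for the unit balls of $\ell_{2}^{n}$ and $\ell_{1}^{n}$, and
$e_{1},\dots,e_{n}$ for the standard basis. The $\eps_{j}$ are
independent uniform signs. We use three standard facts (see
\cite{lt}). For vectors $x_{j}$ in a normed space,
\begin{align}
\E\Big\|\sum\eps_{j}x_{j}\Big\|&\le\sqrt{\pi/2}\;
\E\Big\|\sum g_{j}x_{j}\Big\|,\label{erad}\\
\Big(\E\Big\|\sum g_{j}x_{j}\Big\|^{2}\Big)^{1/2}&\le
c\;\E\Big\|\sum g_{j}x_{j}\Big\|.\label{ekahane}
\end{align}
The {\em Gaussian width} of a nonempty bounded set $S\subset\R^{n}$ is
$W(S)=\E\sup_{z\in S}\langle g,z\rangle$, where
$g=(g_{1},\dots,g_{n})$. If $S$ is finite, then
\begin{equation}\label{emax}
W(S)\le\sqrt{2\log\#S}\;\max_{z\in S}|z|.
\end{equation}

\begin{de}\label{dZ}
For $H\in M_{k}$, set
$$Z(H)=\frac{1}{2k}\tr\exp\begin{pmatrix}0&H\\ H^{*}&0\end{pmatrix}
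\ \ \ \mbox{ and }\ \ \ F(H)=\log Z(H).$$
\end{de}

The eigenvalues of the block matrix are the singular values of $H$ and
their negatives. Hence $Z$ and $F$ are smooth even functions,
$F(0)=0$, and by (\ref{em}),
\begin{equation}\label{eF}
\|H\|-m\le F(H)\le\|H\|.
\end{equation}

The next theorem was conjectured by Bessis, Moussa and Villani and
proved by Stahl \cite{stahl} (see \cite{er} for this formulation and
\cite{he} for another proof).

\begin{thm}\label{tstahl}
Let $P,Q$ be Hermitian matrices of the same size. There is a finite
positive measure $\mu$ on $[-\|Q\|,\|Q\|]$ such that
$\tr e^{P+tQ}=\int e^{tu}\,d\mu(u)$ for all $t\in\R$.
\end{thm}

\begin{rem}\label{rline}
Consequently, for $H,A\in M_{k}$ there is a probability measure $\mu$
on $[-\|A\|,\|A\|]$ such that
\begin{equation}\label{eline}
Z(H+tA)=Z(H)\int e^{tu}\,d\mu(u)\ \ \ \mbox{ for }t\in\R.
\end{equation}
In particular $Z$ and $F$ are convex. The derivative of $F$ at any
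point is a linear functional of norm at most $1$, and the second
derivatives of $F$ are bounded.
\end{rem}

For bounded real random variables, we write $\xi\preceq\eta$ if
$\E e^{u\xi}\le\E e^{u\eta}$ for all $u\in\R$. The following lemma is
a form of the exchange argument of \cite{tr2}.

\begin{lem}\label{lcompare}
Let $\xi$ and $\eta$ be bounded random vectors in $\R^{n}$, each with
independent coordinates, such that $\xi_{j}\preceq\eta_{j}$ for all
$j$. Then for $A_{1},\dots,A_{n}\in M_{k}$,
$$\E Z\Big(\sum\xi_{j}A_{j}\Big)\le\E Z\Big(\sum\eta_{j}A_{j}\Big).$$
\end{lem}

\begin{proof}
By (\ref{eline}), $\E Z(H+\xi_{j}A_{j})\le\E Z(H+\eta_{j}A_{j})$ for
every fixed $H$. Take $\xi$ and $\eta$ independent, and replace the
coordinates one at a time, conditioning on all the others.
\end{proof}

For $F$ we shall obtain an inequality with an error term. We begin
with functions of one variable.

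\begin{lem}\label{lone}
Let $\Lambda(t)=\log\E e^{tU}$ for a bounded random variable $U$. Let
$\gamma$ be a continuously differentiable function and $\eta$ a number
such that $|\Lambda'-\gamma|\le\eta$ on $\R$. Then for a standard
Gaussian variable $g$,
\begin{equation}\label{eone}
\E\Big(\Lambda(g)-\frac{1}{2}g\Lambda'(g)\Big)\le
2\eta\,\E\big(g|g|\Lambda'(g)\big)+\E|\gamma'(g)|.
\end{equation}
\end{lem}

\begin{proof}
Set $\phi(t)=\Lambda(t)+\Lambda(-t)$ and $w(t)=t\phi'(t)$. As $\phi$
is even and convex with $\phi(0)=0$, we have $0\le\phi\le w$. If $U'$
is an independent copy of $U$, then $e^{\phi(t)}=\E\cosh(t(U-U'))$.
Since $y\sinh y\ge 2(\cosh y-1)$, we get $we^{\phi}\ge 2(e^{\phi}-1)$,
so that
$$w\ge 2(1-e^{-\phi})\ge 2\phi-\phi^{2}.$$
Together with $0\le\phi\le w$, this gives
$\phi-w/2\le\frac{1}{2}\min(w^{2},w)$.

Set $q(t)=|t|\int_{-|t|}^{|t|}|\gamma'(a)|\,da$. Since
$w(t)=t(\Lambda'(t)-\Lambda'(-t))$, we have $w\le 2\eta|t|+q$. If
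$q\le 2\eta|t|$, then $w^{2}\le 4\eta|t|w$. Otherwise $w\le 2q$. In
both cases
\begin{equation}\label{epointwise}
\phi(t)-\frac{1}{2}w(t)\le 2\eta|t|w(t)+q(t).
\end{equation}
Put $t=g$ and take expectations. The left side becomes twice the left
side of (\ref{eone}), and $\E(|g|w(g))=2\E(g|g|\Lambda'(g))$. Finally
$$\E q(g)=\int|\gamma'(a)|\,\E\big(|g|1_{|g|\ge|a|}\big)\,da
=2\E|\gamma'(g)|,$$
because $\E(|g|1_{|g|\ge|a|})$ is twice the Gaussian density at $a$.
\end{proof}

\begin{de}\label{ddefect}
Let $A=(A_{1},\dots,A_{n})$ be a tuple in $M_{k}$ and let $s>0$. Set
$$K(A)=\{(b(A_{1}),\dots,b(A_{n}))\;|\;b\in M_{k}^{*},\ \|b\|\le 1\}
\subset\R^{n}.$$
With $f(y)=F(s\sum_{j}y_{j}A_{j})$ for $y\in\R^{n}$, define
\begin{equation}\label{edefect}
\Delta_{s}(A)=\sum_{j=1}^{n}\E\Big(f(g)-f(g-g_{j}e_{j})
-\frac{1}{2}g_{j}\partial_{j}f(g)\Big).
\end{equation}
\end{de}

The set $K(A)$ is compact, convex and symmetric. Its polar is
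$\{y\;|\;\|\sum y_{j}A_{j}\|\le 1\}$, and
$W(K(A))=\E\|\sum g_{j}A_{j}\|$. The quantity $\Delta_{s}(A)$ will be
the derivative of our interpolation.

\begin{prop}\label{pdefect}
Let $C\subset\R^{n}$ be a nonempty compact convex set, and let $P$ be
the Euclidean nearest point map onto $C$. Suppose that
$\|z-Pz\|_{\infty}\le u$ for all $z\in K(A)$. Then
$$\Delta_{s}(A)\le 2s^{2}u\,\E\Big\|\sum_{j}g_{j}|g_{j}|A_{j}\Big\|
+s\sqrt{W(C)\,W(K(A))}.$$
\end{prop}

\begin{proof}
The map $P$ is $1$-Lipschitz, and it is the gradient of the convex
function $z\mapsto\max_{y\in C}(\langle z,y\rangle-|y|^{2}/2)$. Let
$P_{\delta}$ be its convolution with a smooth probability density
supported in $\delta B_{2}$. Then $P_{\delta}$ takes values in $C$ and
$|P_{\delta}z-Pz|\le\delta$. Its Jacobian is everywhere a symmetric
matrix between $0$ and the identity.

By Remark \ref{rline}, $\nabla f$ takes values in $sK(A)$. Set
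$h=sP_{\delta}(s^{-1}\nabla f)$, so that
$|\partial_{j}f-h_{j}|\le s(u+\delta)$ for every $j$. Fix $j$ and
condition on $y=g-g_{j}e_{j}$. By (\ref{eline}), Lemma \ref{lone}
applies to
$$\Lambda(t)=f(y+te_{j})-f(y),\ \ \ \gamma(t)=h_{j}(y+te_{j}),
\ \ \ \eta=s(u+\delta).$$
Summing over $j$, we obtain
\begin{equation}\label{esum}
\Delta_{s}(A)\le
2s(u+\delta)\,\E\sum_{j}g_{j}|g_{j}|\partial_{j}f(g)
+\E\sum_{j}|\partial_{j}h_{j}(g)|.
\end{equation}
The first sum is at most $s\|\sum_{j}g_{j}|g_{j}|A_{j}\|$.

For the second sum, let $M\ge 0$ be the Hessian of $f$ and let $Q$ be
the Jacobian of $P_{\delta}$ at $s^{-1}\nabla f$. The Jacobian of $h$
is $QM$. As $Q^{2}\le Q$,
$$\sum_{j}|\partial_{j}h_{j}|
=\sum_{j}|\langle M^{1/2}Qe_{j},M^{1/2}e_{j}\rangle|
\le\sqrt{\tr(Q^{2}M)\,\tr M}\le\sqrt{\tr(QM)\,\tr M}.$$
Both $h$ and $\nabla f$ are bounded with bounded derivatives, so
Gaussian integration by parts gives
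$$\E\tr(QM)=\E\langle g,h(g)\rangle\le sW(C),\ \ \ \
\E\tr M=\E\langle g,\nabla f(g)\rangle\le sW(K(A)).$$
By the Cauchy--Schwarz inequality, the last term of (\ref{esum}) is at
most $s\sqrt{W(C)W(K(A))}$. Now let $\delta\to 0$.
\end{proof}

\section{Operators into $M_{k}$ and their type constants}

The aim of this section is to prove (\ref{eintro1}). We do so for
operators, since this form passes to embeddings with no extra loss in
the distortion.

\begin{de}\label{dtype}
For a bounded linear map $v:X\to Y$ of normed spaces, let $T_{n}(v)$
be the least number such that
$$\E\Big\|\sum_{j=1}^{n}g_{j}vx_{j}\Big\|^{2}\le
T_{n}(v)^{2}\sum_{j=1}^{n}\|x_{j}\|^{2}\ \ \ \mbox{ for
}x_{1},\dots,x_{n}\in X,$$
and let $T(v)=\sup_{n}T_{n}(v)$.
\end{de}

We have $\|v\|=T_{1}(v)\le T_{2}(v)\le\cdots$, and $T(v)$ is finite
when $Y$ is finite-dimensional.

Write $\mathcal{N}(S,S')$ for the least number of translates of $S'$
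that cover $S$. We shall use the duality theorem of Artstein, Milman
and Szarek \cite{ams}.

\begin{thm}\label{tams}
There are absolute constants $0<\alpha\le 1\le\beta$ such that for
every compact convex symmetric set $K\subset\R^{n}$, with polar
$K^{\circ}$, and every $t>0$,
$$\mathcal{N}(K,tB_{2})\le
\mathcal{N}(B_{2},\alpha tK^{\circ})^{\beta}.$$
\end{thm}

(In \cite{ams}, $K$ has nonempty interior. The general case follows by
working in the span $V$ of $K$, since the orthogonal projection onto
$V$ maps $B_{2}$ onto $B_{2}\cap V$ and $K^{\circ}$ onto
$K^{\circ}\cap V$.)

The next lemma supplies the convex set for Proposition \ref{pdefect}.
Its proof starts with Maurey's empirical method \cite{p1} and the
usual chaining argument.

\begin{lem}\label{lconvex}
Let $v:X\to M_{k}$ have norm $1$, and set $T_{m}=T_{m}(v)$. Let
$A_{j}=vx_{j}$ with $\|x_{j}\|\le 1$ for $1\le j\le n$. There is a
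compact convex set $C\subset\R^{n}$, with nearest point map $P$, such
that
$$W(C)\le c\,T_{m}\sqrt{n\log 2n}\,\log m\ \ \mbox{ and }\ \
\|z-Pz\|_{\infty}\le c\,T_{m}\frac{\sqrt{n}}{m}\ \ \mbox{ for }z\in
K(A).$$
\end{lem}

\begin{proof}
Write $K=K(A)$ and $\|y\|_{A}=\|\sum y_{j}A_{j}\|$. Let $y\in B_{2}$
and let $d\le m$ be a positive integer. As $y/\sqrt{n}\in B_{1}$,
there are independent random vectors $Y_{1},\dots,Y_{d}$ with values
in $\{\pm e_{1},\dots,\pm e_{n}\}$ and with mean $y/\sqrt{n}$. By
symmetrization and (\ref{erad}),
$$\E\Big\|y-\frac{\sqrt{n}}{d}\sum_{i=1}^{d}Y_{i}\Big\|_{A}
\le\frac{2\sqrt{n}}{d}\,\E\Big\|\sum_{i=1}^{d}\eps_{i}Y_{i}\Big\|_{A}
\le 3T_{m}\sqrt{n/d}.$$
Hence $\mathcal{N}(B_{2},3T_{m}\sqrt{n/d}\,K^{\circ})\le(2n)^{d}$. Set
$I=\lfloor\log_{2}m\rfloor$ and
$$t_{i}=3\alpha^{-1}T_{m}\sqrt{n}\,2^{-i/2}\ \ \ \mbox{ for }0\le i\le
I.$$
By Theorem \ref{tams}, there are maps $\pi_{i}:K\to\R^{n}$ with at
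most $(2n)^{\beta 2^{i}}$ values such that $|z-\pi_{i}z|\le t_{i}$.
Set $\pi_{-1}=0$, and note that $|z|\le\sqrt{n}\le t_{0}$ on $K$. For
$0\le i\le I$, the map $\pi_{i}-\pi_{i-1}$ has at most
$(2n)^{\beta 2^{i+1}}$ values, each of length at most $3t_{i}$. By
(\ref{emax}),
$$W(\pi_{I}K)\le\sum_{i=0}^{I}3t_{i}\sqrt{\beta 2^{i+2}\log 2n}
\le c\,T_{m}\sqrt{n\log 2n}\,\log m.$$

Now set
$$\rho=T_{m}\sqrt{n},\ \ \ \ C={\rm conv}(\pi_{I}K)+\rho B_{1}.$$
Since $W(B_{1})\le\sqrt{2\log 2n}$, the bound for $W(C)$ holds. Let
$z\in K$ and $w=z-Pz$. We have $\langle w,y-Pz\rangle\le 0$ for every
$y\in C$. Taking $y=\pi_{I}z\pm\rho e_{j}$, we find
$$\rho|w_{j}|\le\langle w,Pz-\pi_{I}z\rangle
=\langle w,z-\pi_{I}z\rangle-|w|^{2}\le t_{I}|w|-|w|^{2}
\le t_{I}^{2}/4.$$
As $2^{I}\ge m/2$, this is the second assertion.
\end{proof}

We come to the first of the two main theorems.

\begin{thm}\label{tfew}
Let $X$ be any normed space, let $v:X\to M_{k}$ be a bounded linear
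map, and let $m$ satisfy (\ref{em}). Then
$$T(v)\le c\,(\log m)^{7/2}\,T_{m}(v).$$
\end{thm}

\begin{proof}
We may assume that $\|v\|=1$. Write $T=T(v)$ and $T_{m}=T_{m}(v)$, so
that $1\le T_{m}\le T<\infty$, and set
$$\tau=\sqrt{TT_{m}},\ \ \ \ \theta=m/\tau.$$

We first estimate $\Delta_{s}(A)$ for $A=(vx_{1},\dots,vx_{n})$ with
$\|x_{j}\|\le 1$. We have $W(K(A))\le T\sqrt{n}$. The variable
$g_{j}|g_{j}|$ has the same law as $\eps_{j}g_{j}^{2}$, so by
(\ref{erad}),
$$\E\Big\|\sum_{j}g_{j}|g_{j}|A_{j}\Big\|\le
\sqrt{\pi/2}\;T\;\E\Big(\sum_{j}g_{j}^{4}\Big)^{1/2}\le 3T\sqrt{n}.$$
Apply Proposition \ref{pdefect}, first with the set $C$ of Lemma
\ref{lconvex}, and then with $C=\{0\}$ and $u=1$. This gives
\begin{align}
\Delta_{s}(A)&\le c\,\frac{s^{2}n\tau^{2}}{m}
+c\,s\tau\sqrt{n}\,(\log m)^{1/2}(\log 2n)^{1/4},\label{ed1}\\
\Delta_{s}(A)&\le 6s^{2}T\sqrt{n}.\label{ed2}
\end{align}

Let $y_{1},\dots,y_{r}$ be nonzero vectors in $X$ with
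$\sum\|y_{i}\|^{2}=1$. Choose independent indices $i_{1},i_{2},\dots$,
each equal to $i$ with probability $\|y_{i}\|^{2}$, and set
$x_{j}=y_{i_{j}}/\|y_{i_{j}}\|$. For $\lambda>0$, let $N$ be a Poisson
variable with mean $\lambda$. The indices, the $g_{j}$ and $N$ are
taken to be independent. Define
$$\Gamma(\lambda)=\E F\Big(\frac{\theta}{\sqrt{\lambda}}
\sum_{j=1}^{N}g_{j}vx_{j}\Big).$$
Cut the sum into at most $1+N/m$ blocks of length at most $m$. By
(\ref{eF}),
\begin{equation}\label{estart}
\Gamma(m)\le 2\theta T_{m}\le 2\theta\tau.
\end{equation}
Next, let $N_{i}$ be the number of $j\le N$ with $i_{j}=i$. It is a
Poisson variable with mean $\lambda\|y_{i}\|^{2}$. Given
$N_{1},\dots,N_{r}$, the vector
$\lambda^{-1/2}\sum_{j\le N}g_{j}vx_{j}$ has the law of
$$\sum_{i=1}^{r}\Big(\frac{N_{i}}{\lambda\|y_{i}\|^{2}}\Big)^{1/2}
g_{i}vy_{i}.$$
The square roots tend to $1$ in mean as $\lambda\to\infty$. Thus by
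(\ref{eF}),
\begin{equation}\label{eend}
\liminf_{\lambda\to\infty}\Gamma(\lambda)\ge
\theta\,\E\Big\|\sum_{i}g_{i}vy_{i}\Big\|-m
=\theta\Big(\E\Big\|\sum_{i}g_{i}vy_{i}\Big\|-\tau\Big).
\end{equation}

It remains to bound the increase of $\Gamma$. Set
$s=\theta/\sqrt{\lambda}$ and write
$\Gamma(\lambda)=\sum_{n\ge 0}p_{n}a_{n}(s)$, where
$$p_{n}=e^{-\lambda}\frac{\lambda^{n}}{n!},\ \ \ \
a_{n}(s)=\E F\Big(s\sum_{j=1}^{n}g_{j}vx_{j}\Big).$$
Since $|a_{n}(s)|\le sn$ and $|a_{n}'(s)|\le n$, we may differentiate
term by term. We have
$\lambda\,dp_{n}/d\lambda=np_{n}-(n+1)p_{n+1}$, and the pairs
$(g_{j},x_{j})$ are exchangeable. Therefore
$$\lambda\Gamma'(\lambda)
=\sum_{n\ge 1}p_{n}\Big(n\big(a_{n}(s)-a_{n-1}(s)\big)
-\frac{s}{2}a_{n}'(s)\Big)
=\sum_{n\ge 1}p_{n}\,\E\,\Delta_{s}(vx_{1},\dots,vx_{n}).$$
By the inequalities of Cauchy--Schwarz and Jensen,
$$\sum_{n\ge 1}p_{n}\sqrt{n}\,(\log 2n)^{1/4}\le
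\sqrt{\lambda}\,(\log(2\lambda+2))^{1/4}.$$
Recall that $\theta\tau=m$. From (\ref{ed1}) we get
$$\lambda\Gamma'(\lambda)\le c\,\theta\tau(\log m)^{3/4}\ \ \
\mbox{ for }m\le\lambda\le m^{2},$$
and from (\ref{ed2}) we get
$\lambda\Gamma'(\lambda)\le 6\theta^{2}T\lambda^{-1/2}$ for all
$\lambda$. Hence for $\lambda\ge m^{2}$,
\begin{equation}\label{eincrease}
\Gamma(\lambda)-\Gamma(m)\le c\,\theta\tau(\log m)^{7/4}
+\frac{12\theta^{2}T}{m}\le c\,\theta\tau(\log m)^{7/4},
\end{equation}
where we used $\theta T/m=T/\tau\le\tau$.

Combining (\ref{estart}), (\ref{eend}) and (\ref{eincrease}), we
obtain $\E\|\sum g_{i}vy_{i}\|\le c\,\tau(\log m)^{7/4}$. Apply
(\ref{ekahane}) and take the supremum over all $y_{1},\dots,y_{r}$.
The result is
$$T\le c\,(\log m)^{7/4}\sqrt{TT_{m}},$$
which proves the theorem because $T$ is finite.
\end{proof}

\begin{rem}
The estimate (\ref{ed2}) is of the Lindeberg kind. It is effective for
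$\lambda\ge m^{2}$, where the summands are small, and by itself it
gives $T(v)\le c\,T_{m^{2}}(v)$. The projection in Proposition
\ref{pdefect} is what allows the range $m\le\lambda\le m^{2}$.
\end{rem}

\begin{de}
For a finite-dimensional normed space $X$, let $D_{k}(X)$ be the
infimum of the numbers $D$ for which there is a linear map
$v:X\to M_{k}$ with
\begin{equation}\label{eembed}
\|x\|\le\|vx\|\le D\|x\|\ \ \ \mbox{ for }x\in X.
\end{equation}
Let $d(X)$ be the Banach--Mazur distance from $X$ to the Euclidean
space of the same dimension.
\end{de}

Recall that $X$ has {\em type $p$} with constant $a$, where
$1\le p\le 2$, and {\em cotype $2$} with constant $a'$, if for all
finite families in $X$, respectively,
$$\E\Big\|\sum\eps_{j}x_{j}\Big\|^{2}\le
a^{2}\Big(\sum\|x_{j}\|^{p}\Big)^{2/p},\ \ \ \
\sum\|x_{j}\|^{2}\le a'^{2}\,\E\Big\|\sum g_{j}x_{j}\Big\|^{2}.$$

\begin{coro}\label{ctype}
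Let $X$ be a finite-dimensional normed space.

(i) If $X$ has type $p$ with constant $a$, then
$$T(X)\le c\,a\,D_{k}(X)\,m^{1/p-1/2}(\log m)^{7/2}.$$

(ii) If $X$ has cotype $2$ with constant $a'$, then
$$d(X)\le c\,a'\,D_{k}(X)\,(\log m)^{7/2}
\sup\{d(Y)\;|\;Y\subset X,\ \dim Y\le m\}.$$

(iii) If both assumptions hold, then
$$d(X)\le c\,aa'\,D_{k}(X)\,m^{1/p-1/2}(\log m)^{7/2}.$$
\end{coro}

\begin{proof}
For $v$ as in (\ref{eembed}), we have $T(X)\le T(v)$ and
$T_{m}(v)\le DT_{m}(X)$. So Theorem \ref{tfew} gives
$T(X)\le c\,D_{k}(X)(\log m)^{7/2}T_{m}(X)$. Under the assumption of
(i), H\"older's inequality gives
$$\E\Big\|\sum_{j=1}^{m}g_{j}x_{j}\Big\|^{2}\le
a^{2}\,\E\Big(\sum_{j=1}^{m}|g_{j}|^{p}\|x_{j}\|^{p}\Big)^{2/p}
\le a^{2}m^{2/p-1}\sum_{j=1}^{m}\|x_{j}\|^{2},$$
which proves (i). Kwapie\'n's theorem (\cite{kw}; see \cite{tj3})
states that $d(X)\le a'\,T(X)$, and (iii) follows. For (ii), note that
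$m$ vectors span a subspace $Y$ of dimension at most $m$, and that
$T(Y)\le d(Y)$.
\end{proof}

\begin{example}
For $1\le p\le 2$, the spaces $L_{p}$ and $S_{p}$ have type $p$ and
cotype $2$ (see \cite{tj1}). So every finite-dimensional subspace $X$
of either one satisfies
$$d(X)\le c_{p}\,D_{k}(X)\,m^{1/p-1/2}(\log m)^{7/2}.$$
This should be compared with Lewis's bound
$d(X)\le(\dim X)^{1/p-1/2}$ for subspaces of $L_{p}$ \cite{le}.
\end{example}

\begin{example}
Let $1\le p<2$ and $X=\ell_{p}^{r}\oplus_{\infty}\ell_{2}^{5^{r}}$.
Using diagonal matrices for the first summand and rows for the second,
we have $D_{k}(X)\le 2$ for $k=2\cdot 5^{r}$. Here $\dim X\ge k/2$,
the space $X$ has type $p$ with an absolute constant, and
$$T_{n}(X)\le c\,n^{1/p-1/2},\ \ \ \
T(X)\ge\sqrt{2/\pi}\;r^{1/p-1/2}.$$
Thus a number of vectors proportional to $\log k$ is needed to attain
$T(X)$ up to a constant, and the exponent $1/p-1/2$ in Corollary
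\ref{ctype} is best possible.
\end{example}

\section{Subspaces with a symmetric basis}

For an arbitrary space, Theorem \ref{tfew} gives only a necessary
condition for an embedding into $M_{k}$. For a space with a symmetric
basis, we now obtain a condition which is also sufficient, up to
logarithmic factors.

In this section $X=(\R^{n},\|\cdot\|_{X})$, where the norm is
invariant under permutations and changes of sign of the coordinates,
and $2\le m\le n$. Such a norm is monotone in the absolute values of
the coordinates. Set $\varphi(j)=\|e_{1}+\cdots+e_{j}\|_{X}$.

\begin{de}\label{dkappa}
For $x\in\R^{n}$, let $x_{1}^{*}\ge\cdots\ge x_{n}^{*}$ be the numbers
$|x_{i}|$ in decreasing order, and set
$$x'=(x_{1}^{*},\dots,x_{m}^{*},0,\dots,0),\ \ \ \
\bar{x}=(x_{m}^{*},\dots,x_{m}^{*},x_{m+1}^{*},\dots,x_{n}^{*}).$$
Define
$$\omega_{m}=\inf_{\bar{x}\ne 0}\frac{\|x\|_{X}}{|\bar{x}|},\ \ \ \ \
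\kappa_{m}(X)=\sup_{x\ne 0}
\frac{\|x\|_{X}}{\|x'\|_{X}+\omega_{m}|\bar{x}|}.$$
\end{de}

To use Lemma \ref{lcompare}, we replace $\bar{x}$ by a vector with
independent coordinates. Let $J_{1},\dots,J_{n}$ be independent and
uniform on $\{1,\dots,n\}$, independent of the signs, and set
\begin{equation}\label{exi}
\xi=(\eps_{1}\bar{x}_{J_{1}},\dots,\eps_{n}\bar{x}_{J_{n}}).
\end{equation}

\begin{lem}\label{lresample}
If $\bar{x}\ne 0$, then
$$\E\|\xi\|_{X}\ge\frac{1}{2}\|\bar{x}\|_{X}\ \ \ \mbox{ and }\ \ \
\E\exp\Big(\frac{m\|\xi\|_{X}}{2\|\bar{x}\|_{X}}\Big)\le e^{3m}.$$
\end{lem}

\begin{proof}
Let $S=\{J_{1},\dots,J_{n}\}$. Then
$\|\xi\|_{X}\ge\|\sum_{i\in S}\bar{x}_{i}e_{i}\|_{X}$. Each $i$
belongs to $S$ with probability $1-(1-1/n)^{n}\ge 1/2$, so the first
inequality follows from Jensen's inequality.

For the second, let $N_{j}$ be the number of $i$ with $J_{i}\le j$,
and set
$$R=\max_{m\le j\le n}\lceil N_{j}/j\rceil\ge 1.$$
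We claim that $\xi^{*}_{Rj+1}\le\bar{x}_{j+1}$ whenever $j\ge 0$ and
$Rj<n$. For $j<m$ this holds because $\bar{x}_{j+1}$ is the largest
entry of $\bar{x}$. For $j\ge m$ it holds because at most
$N_{j}\le Rj$ of the numbers $|\xi_{i}|$ exceed $\bar{x}_{j+1}$.
Splitting the coordinates of $\xi^{*}$ into residue classes modulo
$R$, we conclude that $\|\xi\|_{X}\le R\|\bar{x}\|_{X}$.

The variable $N_{j}$ is binomial with mean $j$, so that
$\E e^{N_{j}}\le e^{2j}$. For an integer $r\ge 3$,
$$\Prob(R>r)\le\sum_{j\ge m}e^{-(r-2)j}\le 2e^{-(r-2)m}.$$
As $m\ge 2$, it follows that
$$\E e^{mR/2}\le e^{3m/2}+2\sum_{r\ge 3}e^{m(r+1)/2-(r-2)m}
\le e^{3m/2}+4e^{m}\le e^{3m},$$
which is the second inequality.
\end{proof}

Set $L=\log(en/m)$. Let $\zeta$ be a random vector, independent of
$\eps=(\eps_{1},\dots,\eps_{n})$, whose coordinates are independent
and symmetric, with values in $\{0,\pm 1\}$ and with
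$\Prob(\zeta_{i}\ne 0)=m/n$.

\begin{lem}\label{lsandwich}
Let $\bar{x}\ne 0$, and set $b=x_{m}^{*}$ and
$\sigma=|\bar{x}|/\sqrt{n}$. Then for every $i$,
$$\sigma\eps_{i}\preceq\xi_{i}\preceq 2\sigma\eps_{i}+Lb\,\zeta_{i}.$$
\end{lem}

\begin{proof}
The variable $\xi_{i}$ is symmetric and bounded by $b$, and it has
variance $\sigma^{2}$. Thus
$\sigma^{2r}\le\E\xi_{i}^{2r}\le\sigma^{2}b^{2r-2}$ for $r\ge 1$, and
\begin{equation}\label{ecosh}
\cosh\sigma u\le\E e^{u\xi_{i}}\le
1+\frac{\sigma^{2}}{b^{2}}(\cosh bu-1).
\end{equation}
This gives the first relation. Set $t=b|u|$. If $t\le 1$, the right
side of (\ref{ecosh}) is at most
$1+\sigma^{2}u^{2}\le\E e^{2u\sigma\eps_{i}}$. If $t\ge 1$, then
$$\cosh Lt-1=2\sinh^{2}(Lt/2)\ge 2e^{(L-1)t}\sinh^{2}(t/2)
\ge\frac{n}{m}(\cosh t-1).$$
As $\sigma\le b$, the right side of (\ref{ecosh}) is then at most
$1+\frac{m}{n}(\cosh Lt-1)=\E e^{uLb\zeta_{i}}$. Both
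$\E e^{2u\sigma\eps_{i}}$ and $\E e^{uLb\zeta_{i}}$ are at least $1$,
so their product bounds $\E e^{u\xi_{i}}$ for every $u$.
\end{proof}

\begin{prop}\label{pnecessary}
Suppose that $2k\le e^{m}$ and that $v:X\to M_{k}$ satisfies
(\ref{eembed}). Then for all $x\in\R^{n}$,
$$\|x\|_{X}\le 32D\big(L\|x'\|_{X}+\omega_{m}|\bar{x}|\big).$$
\end{prop}

\begin{proof}
For a bounded random vector $\eta$ in $\R^{n}$, set
$$\tn{\eta}=\inf\{a>0\;|\;\E Z(m\,v\eta/a)\le e^{3m}\}.$$
This is a seminorm, because $Z$ is convex and even. By (\ref{eF}),
(\ref{eembed}) and Jensen's inequality,
\begin{align}
&\E\|\eta\|_{X}\le 4\tn{\eta},\label{etn1}\\
&\tn{\eta}\le Da\ \ \ \mbox{ whenever }\ \
\E\exp(m\|\eta\|_{X}/a)\le e^{3m}.\label{etn2}
\end{align}
If $N$ is the number of nonzero coordinates of $\zeta$, then
$\|\zeta\|_{X}\le(1+N/m)\varphi(m)$ and $\E e^{N}\le e^{2m}$. So
(\ref{etn2}) gives $\tn{\zeta}\le D\varphi(m)$.

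Set $w=\tn{\eps}/\sqrt{n}$, a number which does not depend on $x$.
There is nothing to prove if $\bar{x}=0$. If $\bar{x}\ne 0$, let $\xi$
be as in (\ref{exi}). By Lemmas \ref{lcompare} and \ref{lsandwich},
and since $x_{m}^{*}\varphi(m)\le\|x'\|_{X}$,
\begin{equation}\label{etwo}
w|\bar{x}|\le\tn{\xi}\le 2w|\bar{x}|+DL\|x'\|_{X}.
\end{equation}
By Lemma \ref{lresample} and (\ref{etn2}), we have
$\tn{\xi}\le 2D\|\bar{x}\|_{X}\le 2D\|x\|_{X}$. As this holds for
every $x$ with $\bar{x}\ne 0$, the first half of (\ref{etwo}) shows
that $w\le 2D\omega_{m}$. Now Lemma \ref{lresample}, (\ref{etn1}) and
the second half of (\ref{etwo}) give
$$\|\bar{x}\|_{X}\le 8\tn{\xi}\le
32D\omega_{m}|\bar{x}|+8DL\|x'\|_{X}.$$
The assertion follows, since
$\|x\|_{X}\le\|x'\|_{X}+\|\bar{x}\|_{X}$ and $DL\ge 1$.
\end{proof}

In the other direction we use an explicit construction. The splitting
into $m$ blocks in its proof goes back to Montgomery-Smith \cite{mo}.

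\begin{lem}\label{lwalsh}
There is a linear map $B$ from $\R^{n}$ to matrices of size at most
$(en/m)^{m}$ such that
$$\sqrt{m/2}\;|\bar{x}|\le\|B(x)\|\le\|x'\|_{1}+2\sqrt{m}\,|\bar{x}|
\ \ \ \mbox{ for }x\in\R^{n}.$$
\end{lem}

\begin{proof}
Let $V\subset L_{2}(\{-1,1\}^{n})$ be spanned by the Walsh functions
$\eps_{S}=\prod_{i\in S}\eps_{i}$ with $\#S\le m$. Then
$\dim V\le(en/m)^{m}$. Let $B(x)$ be the compression to $V$ of
multiplication by $\sum x_{i}\eps_{i}$, so that
$\|B(x)\|\le\|x\|_{1}$. We have $B(x)=Q+Q^{*}$, where
$Q\eps_{S}=\sum_{i\in S}x_{i}\eps_{S\setminus\{i\}}$. For
$f=\sum f_{S}\eps_{S}\in V$,
$$\|Qf\|^{2}=\sum_{S}\Big|\sum_{i\notin S}x_{i}f_{S\cup\{i\}}\Big|^{2}
\le|x|^{2}\sum_{S}\#S\,|f_{S}|^{2}\le m|x|^{2}\|f\|^{2}.$$
Thus $\|B(x)\|\le 2\sqrt{m}\,|x|$. Applying the first of these two
bounds to the $m$ largest coordinates of $x$ and the second to the
others, we get the upper estimate.

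For the lower estimate we may assume that $x_{m}^{*}>0$. Rank the
coordinates by decreasing absolute value, and split them into $m$
blocks according to the rank modulo $m$. Let $a_{r}$ be the Euclidean
norm of $x$ on the $r$th block. With $x_{j}^{*}=0$ for $j>n$, we have
$$a_{r}^{2}\ge\sum_{j\ge 1}(x_{jm}^{*})^{2}\ge
\frac{|\bar{x}|^{2}}{2m}.$$
Let $Y_{r}=a_{r}^{-1}\sum x_{i}\eps_{i}$, the sum being over the $r$th
block. The $Y_{r}$ are independent and symmetric with variance $1$.
Therefore $f=\prod_{r=1}^{m}(1+Y_{r})/\sqrt{2}$ is a unit vector of
$V$, and $\E(f^{2}Y_{r})=1$ for each $r$. Hence
$\langle B(x)f,f\rangle=\sum_{r}a_{r}\ge\sqrt{m/2}\;|\bar{x}|$.
\end{proof}

We can now state the second main theorem.

\begin{thm}\label{tsymmetric}
Let $X$ be $\R^{n}$ with a norm invariant under permutations and
changes of sign, and let $2\le m\le n$.

(i) If $2k\le e^{m}$, then
$\displaystyle D_{k}(X)\ge\frac{\kappa_{m}(X)}{32\log(en/m)}$.

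(ii) If $k'\ge(6en/m)^{m}$, then $D_{k'}(X)\le 12\,\kappa_{m}(X)$.
\end{thm}

\begin{proof}
Part (i) follows from Proposition \ref{pnecessary}, as $L\ge 1$.

For (ii), observe that $\|x'\|_{X}$ is the largest norm of a
restriction of $x$ to $m$ coordinates. For each set of $m$
coordinates, choose a $\frac{1}{2}$-net with at most $5^{m}$ points in
the dual unit sphere of the corresponding subspace. These functionals
define a linear map $B_{0}$ from $\R^{n}$ to diagonal matrices of size
at most $(5en/m)^{m}$, such that
$$\frac{1}{2}\|x'\|_{X}\le\|B_{0}(x)\|\le\|x'\|_{X}.$$
With $B$ as in Lemma \ref{lwalsh}, set
$$vx=B_{0}(x)\oplus\frac{\omega_{m}}{\sqrt{m}}B(x).$$
This matrix has size at most $(6en/m)^{m}$, and
$$\|vx\|\ge\frac{1}{4}\big(\|x'\|_{X}+\omega_{m}|\bar{x}|\big)
\ge\frac{\|x\|_{X}}{4\kappa_{m}(X)}.$$
Taking $x=e_{1}+\cdots+e_{m}$ in Definition \ref{dkappa}, we see that
$\omega_{m}\le\varphi(m)/\sqrt{m}$. Averaging $x'$ over the
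permutations of its first $m$ coordinates, we see that
$\varphi(m)\|x'\|_{1}/m\le\|x'\|_{X}$. Consequently
$$\frac{\omega_{m}}{\sqrt{m}}\|B(x)\|\le
\|x'\|_{X}+2\omega_{m}|\bar{x}|\le 3\|x\|_{X}.$$
Thus $\|vx\|\le 3\|x\|_{X}$, and (ii) is proved.
\end{proof}

\begin{example}
We compute the parameter for $X=\ell_{p}^{n}$, using
$x_{m}^{*}\le m^{-1/p}\|x'\|_{p}$.

Let $1\le p\le 2$. From
$|\bar{x}|^{2}\le(x_{m}^{*})^{2-p}\|x\|_{p}^{p}$ and the vector
$e_{1}+\cdots+e_{m}$, we get $\omega_{m}=m^{1/p-1/2}$. From
$\|\bar{x}\|_{p}\le n^{1/p-1/2}|\bar{x}|$ and the vector
$e_{1}+\cdots+e_{n}$, we get
$$\frac{1}{2}(n/m)^{1/p-1/2}\le\kappa_{m}(\ell_{p}^{n})\le
(n/m)^{1/p-1/2}.$$

Let $2\le p<\infty$. Then $\omega_{m}=n^{1/p-1/2}$ by H\"older's
inequality. From
$\|\bar{x}\|_{p}^{p}\le(x_{m}^{*})^{p-2}|\bar{x}|^{2}$ and the vector
$e_{1}+\cdots+e_{j}$ with $j=\lceil m(n/m)^{1-2/p}\rceil$, we get
$$\frac{1}{3}(n/m)^{(p-2)/p^{2}}\le\kappa_{m}(\ell_{p}^{n})\le
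2(n/m)^{(p-2)/p^{2}}.$$
In this range $T(\ell_{p}^{n})$ is bounded in $n$, so Theorem
\ref{tsymmetric} detects obstructions which the type constant does
not.
\end{example}

\end{document}
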